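\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{df}[lem]{Definition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\Ub}{\overline{U}}
\newcommand{\Cb}{\overline{C}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Aut}{Aut}

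\title[Symmetric powers over function fields]{Bounded Selmer ranks of symmetric powers over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $\ell$-adic Selmer ranks of the symmetric powers $\Sym^n E$ of a non-isotrivial elliptic curve over a global function field are bounded independently of $n$, and independently of any extension of the constant field. The explicit formula gives only $O(n/\log n)$.
We also treat suitable families of quadratic twists over large finite fields, and show that for almost every twist the central values of all odd symmetric power $L$-functions are simultaneously nonzero.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The symmetric power $L$-functions of an elliptic curve $E$ control the distribution of its Frobenius traces. In particular, their orders of vanishing $r_n(E)$ at the central point govern the Chebyshev bias of these traces; see \cite{Maz08}, \cite{Sar07} over $\QQ$ and \cite{CFJ16} over function fields.
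Although the conductor grows with $n$, one expects $r_n(E)$ to stay bounded, and usually to be as small as the sign of the functional equation permits (see \cite{Sar07} and the computations of \cite{MW06}). By the conjecture of Bloch and Kato \cite{BK90}, the same should hold for Selmer ranks.

Over a function field the $L$-function is a polynomial of degree $O(n)$ \cite[Lem 2.1]{CFJ16}, and the explicit formula, used as in \cite{Bru92}, lowers the resulting bound on the ranks to $O(n/\log n)$. Katz's monodromy theorems \cite{Kat02} give the generic rank in families of twists, but for one $n$ at a time. We know of no better bound for a general curve, even for Selmer ranks. This article proves the boundedness of the Selmer ranks for every non-isotrivial curve over a function field. It also proves the sharp analytic prediction, for all odd $n$ at once, for almost all curves in certain families.

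Let $K$ be the function field of a smooth projective geometrically connected curve $C$ over a finite field $\FF_q$ of characteristic $p$. Let $E/K$ have nonconstant $j$-invariant, and let $\ell\neq p$ be an odd prime. The first cohomology of $E$ is a lisse $\QQ_\ell$-sheaf $V$ of rank two on an open subset $\iota:U\hookrightarrow C$. For $n\geq 1$ we have
\[ L(\Sym^nE,u)=\det(1-uF\mid H_n),\qquad H_n:=H^1(\Cb,\iota_*\Sym^nV), \]
where $F$ is the geometric Frobenius. Thus $r_n(E)$ is the multiplicity of $q^{(n+1)/2}$ as a root of the characteristic polynomial of $F$. For odd $n$, the eigenspace for this eigenvalue is the Bloch--Kato Selmer group of $\Sym^nV(\frac{n+1}{2})$.

After some preparation on Iwasawa modules in \S\ref{Iw}, we prove our main theorem in \S\ref{Bdd}.

\begin{thm}\label{A}
There is a constant $c=c(E,\ell)$ such that for all odd $n\geq1$ and all $m\geq1$,
\[ \dim_{\QQ_\ell}H^1_f\bigl(K\FF_{q^m},\ \Sym^nV(\tfrac{n+1}{2})\bigr)\leq c. \]
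\end{thm}

Equivalently, the space of Tate classes over $\overline{\FF}_q$ in $H_n$, which is the main piece of the cohomology of the $n$-th Kuga--Sato variety of $E$, has bounded dimension. The full statement, Theorem \ref{main}, includes even $n$ and allows a twist by any fixed pure sheaf. The constant must depend on $E$ (Remark \ref{sharp}).

The proof bounds all the Selmer groups by specializations of one finitely generated module over the Iwasawa algebra of an open subgroup of $\SL_2(\ZZ_\ell)$. The logarithm saved by the explicit formula forces this module to be torsion, and a theorem of Fu \cite{Fu24} then bounds its specializations. The idea of improving a weak analytic estimate in this way is due to Calegari and Emerton \cite{CE09}, who used it for multiplicities of automorphic forms. Marshall \cite{Mar12} and Fu developed it in the weight aspect. Iwasawa modules were used to bound ranks in towers of function fields by Ellenberg \cite{Ell06}. Our module also gives a power saving for Mordell--Weil ranks in the projective division tower of $E$ (Corollary \ref{tower}).

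In \S\ref{Braid} we count orbits of a braid group, and in \S\ref{Twists} we apply the count to quadratic twists. Take $K=\FF_q(t)$ with $p\geq5$, and suppose that
\begin{itemize}
\item[$(*)$] $E$ has good reduction at $\infty$, and each of its bad fibres has Kodaira type $\mathrm{II}$, $\mathrm{III}$, $\mathrm{I}^*_\nu$ $(\nu\geq0)$, $\mathrm{III}^*$ or $\mathrm{II}^*$.
\end{itemize}
Any curve can be made to satisfy $(*)$ by a quadratic twist, a finite extension of $\FF_q$ and a change of coordinate. Let $\cP_d$ be the variety of monic squarefree polynomials of degree $d$ that do not vanish at any bad place, and let $E_f$ be the quadratic twist of $E$ by $f$.

\begin{thm}\label{B}
Assume $(*)$. For every $\varepsilon>0$ and all sufficiently large even $d$,
\[ \limsup_{m\to\infty}\ \frac{\#\{f\in\cP_d(\FF_{q^{2m}})\ :\ r_n(E_f)>0\text{ for some odd }n\}}{\#\cP_d(\FF_{q^{2m}})}<\varepsilon . \]
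Here $E_f$ is regarded as a curve over $\FF_{q^{2m}}(t)$.
\end{thm}

Infinitely many values of $n$ are involved, so this does not follow from equidistribution for each $n$. Instead we observe that a single central zero forces, for \emph{every} large prime $\ell$, a central zero modulo $\ell$ in one of the $(\ell-1)/2$ odd weights below $\ell$. We show that this happens at $k$ given primes with probability less than $2^{-k}$. The use of components of Hurwitz spaces to compute such probabilities comes from \cite{EVW16}. It was applied to nonvanishing modulo $\ell$ in \cite{ELS20} and to Selmer groups of twists in \cite{EL23}.

We do not prove that the analytic ranks $r_n(E)$ are bounded for every $E$. This would follow from Theorem \ref{main} together with the conjectural semisimplicity of Frobenius on $H_n$, but our method does not bound the size of a Jordan block. In Theorem \ref{B} all signs are $+1$; we have no analogue for curves with multiplicative reduction or with negative signs.

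\section{Notation}\label{notation}

We keep $C$, $K$, $E$ and $\ell$ as in the introduction. The open subset $\iota:U\hookrightarrow C$ is nonempty and affine, and $E$ extends to an elliptic curve $\pi:\mathcal E\to U$. We write
\[ T:=R^1\pi_*\ZZ_\ell,\qquad V:=T[1/\ell]. \]
The sheaf $T$ is pure of weight $1$ and has determinant $\ZZ_\ell(-1)$. By Igusa's theorem \cite{Igu59}, its geometric monodromy group is open in $\SL_2(\ZZ_\ell)$, and equals $\SL_2(\ZZ_\ell)$ for all large $\ell$.

A bar denotes base change from the constant field to its algebraic closure. We write $M^F$ and $M_F$ for the kernel and the cokernel of $F-1$ on $M$. We fix an embedding $\overline{\QQ}_\ell\hookrightarrow\CC$.

If $q$ is a square, $\ZZ_\ell(\frac12)$ denotes the geometrically constant sheaf of rank one on which $F$ acts by $q^{-1/2}$. Then $\cT:=T(\frac12)$ is pure of weight $0$ and has trivial determinant.

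Let $\cL$ be a lisse $\QQ_\ell$-sheaf on $U$, pure of weight $w\in\ZZ$. We put
\[ H(\cL):=H^1(\Cb,\iota_*\cL)=\operatorname{im}\bigl(H^1_c(\Ub,\cL)\to H^1(\Ub,\cL)\bigr), \]
\[ \tau(\cL):=\sum_{\zeta}\dim\ker\bigl(F-\zeta q^{(w+1)/2}\mid H(\cL)\otimes\overline{\QQ}_\ell\bigr), \]
where $\zeta$ runs over all roots of unity. The number $\tau(\cL)$ is unchanged by Tate twists, including half-integral ones. It does not decrease when we pull $\cL$ back to a connected finite \'etale cover of $U$, viewed over its own constant field, because pullback is injective on $H(\cL)$.

Suppose that $w=-1$. The Selmer group $H^1_f(K,\cL)$ consists of the classes that are unramified at every place, so it equals $H^1(C,\iota_*\cL)$. Since $H^0(\Ub,\cL)_F=0$ for weight reasons, the Hochschild--Serre spectral sequence identifies it with $H(\cL)^F$. Hence
\begin{equation}\label{seltau}
\dim H^1_f(K\FF_{q^m},\cL)=\dim\ker(F^m-1\mid H(\cL))\leq\tau(\cL)\qquad\text{for all }m\geq1.
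\end{equation}

For $i\geq1$ let $G(i)$ be the kernel of $\SL_2(\ZZ_\ell)\to\SL_2(\ZZ/\ell^i)$.

\section{Results on Iwasawa modules}\label{Iw}

Fix $i_0\geq1$, and put $G=G(i_0)$ and $\Lambda=\ZZ_\ell[[G]]$. The ring $\Lambda$ is a compact Noetherian local domain; let $\frakm$ be its maximal ideal. The \emph{rank} of a finitely generated $\Lambda$-module is its dimension after extension of scalars to the skew field of fractions of $\Lambda$.

\begin{lem}\label{functor}
Let $h$ be a right exact additive functor from finite left $\Lambda$-modules to finite abelian groups. Then there are a finitely generated right $\Lambda$-module $Y$ and a natural isomorphism $Y\otimes_\Lambda M\simeq h(M)$.
\end{lem}
\begin{proof}
The ring $\Lambda_i:=\Lambda/\frakm^i$ is finite, and $Y_i:=h(\Lambda_i)$ is a right $\Lambda_i$-module by functoriality. For a finite $\Lambda_i$-module $M$ there is a natural map $Y_i\otimes_{\Lambda}M\to h(M)$. It is bijective when $M$ is free over $\Lambda_i$, and hence always, because both sides are right exact. In particular $Y_j/Y_j\frakm^i=Y_i$ for $j\geq i$.

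Put $Y=\varprojlim Y_i$. Lift a finite set of generators of $Y_1$ to $Y$. The lifts generate each $Y_i$ by Nakayama's lemma, so they generate $Y$ by compactness. The kernel of $Y\to Y_i$ is the closure of $Y\frakm^i$, and $Y\frakm^i$ is already compact. Therefore $Y/Y\frakm^i=Y_i$, and the lemma follows.
\end{proof}

\begin{thm}[Fu]\label{Fu}
Let $Y$ be a finitely generated right $\Lambda$-module of rank $r$. Then
\[ \rank_{\ZZ_\ell}\bigl(Y\otimes_\Lambda\Sym^n\ZZ_\ell^2\bigr)=r(n+1)+O(1)\qquad(n\geq0). \]
\end{thm}
\begin{proof}
For $G=G(1)$ this is the case of one factor of \cite[Thm 1.4]{Fu24}; recall that $\ell$ is odd. In general we apply that case to $Y\otimes_\Lambda\ZZ_\ell[[G(1)]]$. This module has rank $r$ over $\ZZ_\ell[[G(1)]]$, and its tensor product with $\Sym^n\ZZ_\ell^2$ over that ring is $Y\otimes_\Lambda\Sym^n\ZZ_\ell^2$.
\end{proof}

\section{The explicit formula and boundedness of Selmer ranks}\label{Bdd}

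Let $\cM$ be a torsion free lisse $\ZZ_\ell$-sheaf on $U$ of rank $e$, pure of weight $-1$.

\begin{lem}\label{normalize}
After replacing $U$ by a connected finite \'etale cover, the following hold.
\begin{itemize}
\item[(a)] The number $q$ is a square, and $\cM/\ell$ is a constant sheaf.
\item[(b)] The images of $\pi_1(U)$ and $\pi_1(\Ub)$ acting on $\cT$ are both equal to $G=G(i_0)$, for some $i_0\geq1$.
\item[(c)] The Frobenius $F$ acts trivially on $H^1_c(\Ub,\FF_\ell)$.
\end{itemize}
\end{lem}
\begin{proof}
First arrange (a), which persists in further covers. Then $\pi_1(U)$ acts on $\cT$ through $\SL_2(\ZZ_\ell)$. Choose $i_0$ such that $G(i_0)$ lies in the image of $\pi_1(\Ub)$, and pass to the cover defined by the preimage of $G(i_0)$ in $\pi_1(U)$. This gives (b). A finite extension of the constant field gives (c) and preserves (b).
\end{proof}

We assume (a), (b) and (c) up to and including Proposition \ref{torsion}. Put
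\[ \cL_n:=\Sym^n\cT\otimes\cM . \]
This sheaf is pure of weight $-1$, and $\cL_n/\ell$ is constant of rank $e(n+1)$.

\begin{lem}\label{roots}
We have $\tau(\cL_n[1/\ell])\leq\rank_{\ZZ_\ell}H^1(\Ub,\cL_n)_F$.
\end{lem}
\begin{proof}
Since $H^0_c(\Ub,\cL_n/\ell)=0$, the module $H^1_c(\Ub,\cL_n)$ is torsion free. There is an $F$-equivariant injection
\begin{equation}\label{inj}
H^1_c(\Ub,\cL_n)/\ell\hookrightarrow H^1_c(\Ub,\cL_n/\ell)=H^1_c(\Ub,\FF_\ell)^{\oplus e(n+1)}.
\end{equation}
By (c), every eigenvalue $\alpha$ of $F$ on $H^1_c(\Ub,\cL_n)$ therefore has $(\alpha-1)/\ell$ integral. As $\ell$ is odd, the only root of unity with this property is $1$. Now $H(\cL_n[1/\ell])$ is a quotient of $H^1_c(\Ub,\cL_n[1/\ell])$ and a subspace of $H^1(\Ub,\cL_n[1/\ell])$. Hence
\[ \tau(\cL_n[1/\ell])=\dim H(\cL_n[1/\ell])^F\leq\dim H^1(\Ub,\cL_n[1/\ell])^F. \]
Finally, the kernel and the cokernel of $F-1$ have the same dimension.
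\end{proof}

\begin{lem}\label{explicit}
We have $\rank_{\ZZ_\ell}H^1(\Ub,\cL_n)_F=O(n/\log n)$ as $n\to\infty$.
\end{lem}
\begin{proof}
Put $\cL'_n:=\cL_n^\vee(1)$. After inverting $\ell$ this is $\Sym^n\cT\otimes\cM^\vee(1)$, which is again pure of weight $-1$. Let $\alpha_1,\dots,\alpha_{\beta}$ be the eigenvalues of $F$ on $H^1_c(\Ub,\cL'_n[1/\ell])$, and let $\mu$ be the number of them that equal $1$. By Poincar\'e duality the rank in question is at most $\mu$.

By \cite[Thm 3.3.1]{Del80} we have $|\alpha_j|\leq1$. The sheaf $\cL'_n/\ell$ is geometrically constant, so the analogue of (\ref{inj}) gives $\beta=O(n)$. For $n\geq e$ we have $H^2_c(\Ub,\cL'_n[1/\ell])=0$, because $\Sym^nV$ is geometrically irreducible of rank greater than $e$. The trace formula then reads
\[ \sum_j\alpha_j^i=-\sum_{x\in U(\FF_{q^i})}\operatorname{tr}(F_x\mid\Sym^n\cT)\,\operatorname{tr}(F_x\mid\cM^\vee(1)), \]
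where $F_x$ is the Frobenius of $\FF_{q^i}$ at $x$. The second trace has absolute value at most $eq^{-i/2}$.

Write $\exp(\pm\sqrt{-1}\,\theta_x)$ for the eigenvalues of $F_x$ on $\cT$. Then $a_x=2q^{i/2}\cos\theta_x$ is an integer. If $a_x^2\neq4q^i$, then $4q^i\sin^2\theta_x\geq1$, and so
\[ |\operatorname{tr}(F_x\mid\Sym^n\cT)|=\left|\frac{\sin(n+1)\theta_x}{\sin\theta_x}\right|\leq2q^{i/2}. \]
If $a_x^2=4q^i$, we use the bound $n+1$. In this case the fibre at $x$ is supersingular. Since the $j$-invariant is nonconstant, $\Ub$ has only finitely many such points. It follows that
\[ \sum_j\alpha_j^i=O(q^i+nq^{-i/2}), \]
uniformly in $i\geq1$ and $n\geq e$.

The Fej\'er kernel $\Phi_N(z)=1+2\operatorname{Re}\sum_{i=1}^{N-1}(1-i/N)z^i$ is harmonic and is nonnegative on the unit circle, hence on the closed unit disc. Also $\Phi_N(1)=N$. Therefore
\[ N\mu\leq\sum_j\Phi_N(\alpha_j)\leq\beta+2\sum_{i=1}^{N-1}\Bigl|\sum_j\alpha_j^i\Bigr|=O(n+q^N). \]
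Take $N=\lfloor\log_qn\rfloor$.
\end{proof}

By (b), every $\Lambda$-module $M$ that is finitely generated over $\ZZ_\ell$ defines a lisse sheaf on $U$, which we also call $M$. The module $\Sym^n\ZZ_\ell^2$ defines $\Sym^n\cT$.

\begin{prop}\label{torsion}
There is a finitely generated right $\Lambda$-module $Y$ of rank $0$ such that
\[ Y\otimes_\Lambda M\simeq H^1(\Ub,M\otimes\cM)_F \]
for every $\Lambda$-module $M$ that is finitely generated over $\ZZ_\ell$.
\end{prop}
\begin{proof}
For finite $M$ put $h(M)=H^1(\Ub,M\otimes\cM)_F$. This is a finite group. The sheaf $\cM$ is flat over $\ZZ_\ell$, and $H^2(\Ub,-)$ vanishes on $\ell$-power torsion sheaves because $\Ub$ is an affine curve. So $h$ is right exact. Let $Y$ be the module given by Lemma \ref{functor}.

For general $M$, apply the isomorphism to $M/\ell^i$ and pass to the limit. On the left we obtain $Y\otimes_\Lambda M$, since this module is finitely generated over $\ZZ_\ell$. On the right we obtain $H^1(\Ub,M\otimes\cM)_F$, since inverse limits of finite groups are exact.

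Let $r$ be the rank of $Y$. Theorem \ref{Fu} and Lemma \ref{explicit} give
\[ r(n+1)+O(1)=\rank_{\ZZ_\ell}H^1(\Ub,\cL_n)_F=O(n/\log n), \]
so $r=0$.
\end{proof}

We now drop the assumptions (a), (b) and (c).

\begin{thm}\label{main}
Let $\cG$ be a lisse $\QQ_\ell$-sheaf on $U$, pure of weight $w\in\ZZ$. Then
\[ \sup_{n\geq0}\ \tau(\Sym^nV\otimes\cG)<\infty. \]
\end{thm}
\begin{proof}
Since $\tau$ does not decrease in covers, we may assume that $q$ is a square. Let $\cM$ be a lattice in $\cG(\frac{w+1}{2})$. For the same reason we may assume the conclusions of Lemma \ref{normalize}. The twist of $\Sym^nV\otimes\cG$ by $\frac{n+w+1}{2}$ is $\cL_n[1/\ell]$. By Lemma \ref{roots} and Proposition \ref{torsion},
\[ \tau(\Sym^nV\otimes\cG)\leq\rank_{\ZZ_\ell}\bigl(Y\otimes_\Lambda\Sym^n\ZZ_\ell^2\bigr), \]
where $Y$ has rank $0$ and does not depend on $n$. The right side is bounded by Theorem \ref{Fu}.
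\end{proof}

Theorem \ref{A} follows from the case $\cG=\QQ_\ell$ and (\ref{seltau}).

\begin{cor}\label{tower}
Let $K_i/K$ be the extension cut out by the projective representation on $E[\ell^i]$, with values in $\PGL_2(\ZZ/\ell^i)$, so that $[K_i:K]\asymp\ell^{3i}$. For every abelian variety $A/K$,
\[ \rank A(K_i)=O(\ell^{2i}). \]
\end{cor}
\begin{proof}
Shrink $U$ so that $A$ has good reduction on it, take $\cM=T_\ell A$, and pass to a cover as in Lemma \ref{normalize}. For $i\geq i_0$ let $U_i\to U$ be the cover with group $G/G(i)$. It is geometrically connected. Its function field contains $K_i$, because $\cT$ and $T$ define the same projective representation.

Kummer theory embeds $A(K_i)\otimes\QQ_\ell$ into $H^1(U_i,\cM[1/\ell])$. For weight reasons this space equals $H^1(\Ub_i,\cM[1/\ell])^F$. By Shapiro's lemma and Proposition \ref{torsion}, its dimension is the $\ZZ_\ell$-rank of $Y\otimes_\Lambda\ZZ_\ell[G/G(i)]$. A theorem of Harris (\cite{Har79}; see also \cite{BLLS14}) says that for a finitely generated module of rank $r$ this number is $r[G:G(i)]+O(\ell^{(\dim G-1)i})$. Here $r=0$ and $\dim G=3$.
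\end{proof}

\begin{rem}\label{sharp}
The constant in Theorem \ref{A} cannot be absolute, even if finitely many $n$ are discarded. Let $\lambda>3$ be a prime with $\lambda\equiv3\bmod4$ such that $p$ is inert in $\QQ(\sqrt{-\lambda})$, and let $h$ be the class number of this field. For each $n\geq1$, Hecke characters of conductor dividing $\sqrt{-\lambda}$ give $h$ newforms of weight $n+2$ and level dividing $\lambda^2$. They have nebentypus of order at most $2$, and $a_p=0$. By \cite{Del71}, each of them contributes the two roots of $X^2\pm p^{n+1}$ to $H_n$, for the universal elliptic curve over $Y_1(\lambda^2)_{\FF_p}$. Over $\FF_{p^4}$ this curve therefore has Selmer rank at least $2h$ for every odd $n$.
\end{rem}

\section{Braid orbits of affine cocycles}\label{Braid}

This section is purely group theoretic. Let $\ell_1,\dots,\ell_k$ be distinct odd primes, and let $\Sigma=\bigoplus_i\Sigma_i$, where $\Sigma_i$ is a nonzero finite dimensional $\FF_{\ell_i}$-vector space. Let $g_1,\dots,g_b\in\Aut(\Sigma)$ generate a group $\Gamma$. We assume that
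\begin{itemize}
\item $g_1\cdots g_b=1$, and each $g_j-1$ is invertible;
\item each $\Sigma_i$ is an absolutely irreducible representation of $\Gamma$.
\end{itemize}
A \emph{reflection} is an affine map $x\mapsto v-x$ of $\Sigma$. As $|\Sigma|$ is odd, any two reflections are conjugate by a translation. The set $\mathcal R$ of reflections generates the group $D=\Sigma\rtimes\{\pm1\}$.

\begin{df}
Let $d\geq2$ be even. An \emph{affine cocycle} is a tuple
\[ (\rho_1,\dots,\rho_b,s_1,\dots,s_d) \]
of affine automorphisms of $\Sigma$ with product $1$, such that $\rho_j$ has linear part $g_j$ and each $s_i$ is a reflection. It is \emph{nondegenerate} if its entries have no common fixed point on any $\Sigma_i$.
\end{df}

We call the $\rho_j$ \emph{fixed entries} and the $s_i$ \emph{mobile entries}. A \emph{move} replaces two adjacent entries $(x,y)$, at least one of them mobile, by $(xyx^{-1},x)$ or by $(y,y^{-1}xy)$. The labels ``fixed'' and ``mobile'' travel with the entries. Two affine cocycles are \emph{equivalent} if a sequence of moves carries one to the other. Moves preserve the group generated by the entries, so they preserve nondegeneracy.

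We will use the following standard observation repeatedly. A block of consecutive mobile entries with product $1$ can be moved past a neighbouring entry $x$ in two ways. In one of them nothing changes. In the other, $x$ is unchanged and the block is conjugated by $x^{\pm1}$. Consequently:
\begin{equation}\label{block}
\parbox{0.82\textwidth}{such a block can be conjugated by any element of the group generated by the remaining entries, without changing those entries.}
\end{equation}

\begin{lem}\label{pairs}
Let $N\geq1$ and $d\geq(2N+1)|\Sigma|$, and let $t_1,\dots,t_N$ be any reflections. Every nondegenerate affine cocycle is equivalent to one that has the same fixed entries and ends in $(t_1,t_1,\dots,t_N,t_N)$.
\end{lem}
\begin{proof}
Let $A$ be the group generated by the entries, and let $v$ be the fixed point of $s_1$. For $x\in A$, the element $xs_1x^{-1}s_1$ is the translation by $2(xv-v)$. By nondegeneracy, the translations in $A$ thus form a $\Gamma$-submodule of $\Sigma$ with nonzero projection to every $\Sigma_i$. The $\Sigma_i$ are irreducible and have coprime orders, so $A$ contains all translations.

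Some reflection $s$ occurs at least $2N+1$ times among the mobile entries. Bring $2N$ copies of $s$ to the right end by moves $(s,y)\mapsto(sys^{-1},s)$. The other entries still include a copy of $s$, so they generate $A$. Now apply (\ref{block}) to each of the $N$ blocks $(s,s)$.
\end{proof}

\begin{lem}\label{linear}
For $d$ large, every nondegenerate affine cocycle is equivalent to one in which $\rho_j=g_j$ for all $j$, and in which the mobile entries generate $D$ and have product $1$.
\end{lem}
\begin{proof}
Fix $j$. Since $g_j-1$ is invertible, $\rho_j$ has a unique fixed point $u$. Let $t$ be the reflection with $t(u)=\rho_j^{-1}(0)$. By Lemma \ref{pairs} we may assume that the tuple ends in $(t,t)$. Move this block to the position just after $\rho_j$, without changing anything. Two moves replace $(\rho_j,t)$ by
\[ \bigl((\rho_jt)\rho_j(\rho_jt)^{-1},\ \rho_jt\rho_j^{-1}\bigr). \]
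The new fixed entry has linear part $g_j$ and fixes $\rho_jt(u)=0$, so it equals $g_j$. Return the two mobile entries to the right of $\rho_b$ by moves $(s,\rho)\mapsto(\rho,\rho^{-1}s\rho)$. The other fixed entries have not changed.

After doing this for each $j$, the mobile entries have product $1$, because $g_1\cdots g_b=1$. Finally, apply Lemma \ref{pairs} with $t_1,\dots,t_N$ a list of all the reflections.
\end{proof}

Let $\widetilde D$ be the group with generators $[s]$ for $s\in\mathcal R$ and relations $[s][t][s]^{-1}=[sts^{-1}]$. It has a surjection onto $D$, and a degree homomorphism to $\ZZ$ that sends each $[s]$ to $1$. We need the theorem of Conway and Parker \cite[Appendix]{FV91}, in the form given by Ellenberg, Venkatesh and Westerland; see \cite[Thm 3.1]{Woo21}. It applies to any finite group with a generating conjugacy class, and for $(D,\mathcal R)$ it reads as follows.

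\begin{thm}[Conway--Parker]\label{CP}
For all large $d$, the map $(s_1,\dots,s_d)\mapsto[s_1]\cdots[s_d]$ induces a bijection from the set of tuples in $\mathcal R^d$ that generate $D$, taken up to moves, onto the set of elements of degree $d$ in $\widetilde D$.
\end{thm}

\begin{prop}\label{orbits}
For all large even $d$, there are at most $\ell_1\cdots\ell_k$ equivalence classes of nondegenerate affine cocycles.
\end{prop}
\begin{proof}
If $w\in\widetilde D$ has image $\bar w\in D$, then $w[s]w^{-1}=[\bar ws\bar w^{-1}]$. Hence $\widetilde D$ is a central extension of $D$. Also, all the generators $[s]$ are conjugate, so the degree identifies $\widetilde D^{\mathrm{ab}}$ with $\ZZ$. The element $\eta=[s]^2$ is central and does not depend on $s$. The group $\Gamma$ acts on $D$ by conjugation and preserves $\mathcal R$, so it acts on $\widetilde D$ and fixes $\eta$.

Let $Z$ be the group of elements of degree $0$ in $\ker(\widetilde D\to D)$. By the five term exact sequence of the central extension, $Z$ is a $\Gamma$-equivariant quotient of $H_2(D,\ZZ)$. Since $|\Sigma|$ is odd,
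\[ H_2(D,\ZZ)=\textstyle\bigwedge^2\Sigma=\bigoplus_i\bigwedge^2\Sigma_i . \]
By Schur's lemma, the space of $\Gamma$-invariant alternating forms on $\Sigma_i$ has dimension at most $1$. The group of coinvariants $Z_\Gamma$ therefore has order at most $\ell_1\cdots\ell_k$.

It suffices to consider cocycles of the shape given by Lemma \ref{linear}. For these we can write $[s_1]\cdots[s_d]=z\eta^{d/2}$ with $z\in Z$. By Theorem \ref{CP}, the element $z$ determines the equivalence class. We claim that its image in $Z_\Gamma$ already does so.

Choose an even $d_1$ such that Theorem \ref{CP} holds for all lengths at least $d_1$, and let $d\geq2d_1$. Let $y\in Z$. There are generating tuples $\mathbf s'$ and $\mathbf s''$, of lengths $d-d_1$ and $d_1$, with images $zy^{-1}\eta^{(d-d_1)/2}$ and $y\eta^{d_1/2}$ in $\widetilde D$. Both have product $1$ in $D$. By Theorem \ref{CP}, moves among the mobile entries carry $(s_1,\dots,s_d)$ to $(\mathbf s',\mathbf s'')$. By (\ref{block}) we may then conjugate $\mathbf s''$ by $\rho_j=g_j$. This keeps the shape of the cocycle and replaces $z$ by $z\cdot y^{-1}g_j(y)$. The elements $y^{-1}g_j(y)$ generate the kernel of $Z\to Z_\Gamma$, which proves the claim.
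\end{proof}

\section{An application to quadratic twists}\label{Twists}

Let $p\geq5$ and $K=\FF_q(t)$, and assume $(*)$. Let $B\subset\mathbb A^1$ be the locus of bad reduction, and put $U=\PP^1\smallsetminus B$. The letter $Q$ denotes an even power of $q$. It is the square of an integer prime to $6$, so $Q\equiv1\bmod24$. All primes $\ell$ in this section satisfy $\ell\geq5$ and $\ell\neq p$. We write $T_\ell$ for $T$ when $\ell$ varies.

For $f\in\cP_d(\FF_Q)$ with $d$ even, let $\chi_f$ be the quadratic character of the cover $y^2=f(t)$. It is unramified at $\infty$. Let $U_f$ be the complement of the zeros of $f$ in $U_{\FF_Q}$. For odd $n$ put
\[ W_{n,\ell}:=\Sym^n(T_\ell\otimes\chi_f)(\tfrac{n+1}{2})=\Sym^nT_\ell(\tfrac{n+1}{2})\otimes\chi_f , \]
\[ S_{n,\ell}(f):=H^1(\Ub_f,W_{n,\ell}/\ell)^F , \]
where $F$ is now the Frobenius of $\FF_Q$.

Since $p\geq5$, the sheaf $T_\ell\otimes\chi_f$ is tamely ramified. By $(*)$, a generator of tame inertia at a point outside $\Ub_f$ acts on it with eigenvalues $\zeta^{\pm1}$, where $\zeta$ has order $2$, $4$ or $6$. Its eigenvalues on $W_{n,\ell}$ are odd powers of $\zeta$, and none of them is congruent to $1$ modulo a prime above $\ell$. The cohomology of each inertia group therefore vanishes on every subquotient $M$ of $W_{n,\ell}$. It follows that
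\begin{equation}\label{clean}
H^i_c(\Ub_f,M)=H^i(\Ub_f,M),\quad\text{and these groups vanish for }i\neq1 .
\end{equation}
In particular, $H^1(\Ub_f,-)$ is exact on such subquotients. The module $H^1(\Ub_f,W_{n,\ell})$ is free with reduction $H^1(\Ub_f,W_{n,\ell}/\ell)$, and $r_n(E_f)$ is the multiplicity of $1$ as a root of the characteristic polynomial of $F$ on it.

\begin{lem}\label{weights}
Suppose that $r_n(E_f)>0$ for some odd $n$. Then for every $\ell$ there is an odd $a\leq\ell-2$ with $S_{a,\ell}(f)\neq0$.
\end{lem}
\begin{proof}
The sheaf $\cT_f=T_\ell(\frac12)\otimes\chi_f$ has trivial determinant, and $W_{n,\ell}=(\Sym^n\cT_f)(\frac12)$. The irreducible representations of $\SL_2(\FF_\ell)$ over $\FF_\ell$ are the $\Sym^a\FF_\ell^2$ with $0\leq a\leq\ell-1$. The action of $-1$ shows that only odd $a$ occur in $\Sym^n\FF_\ell^2$. So $W_{n,\ell}/\ell$ has a filtration whose graded pieces are of the form $W_{a,\ell}/\ell$, with $a$ odd and $a\leq\ell-2$.

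By hypothesis, $\det(1-F)$ vanishes on $H^1(\Ub_f,W_{n,\ell}/\ell)$. By exactness it vanishes on the cohomology of one of the graded pieces.
\end{proof}

\begin{lem}\label{even}
For odd $a\leq\ell-2$, the $\FF_\ell$-dimension of $S_{a,\ell}(f)$ is even.
\end{lem}
\begin{proof}
The sign in the functional equation of $L(\Sym^aE_f,u)$ is $\det(-F\mid H^1(\Ub_f,W_{a,\ell}))$. By the product formula \cite{Lau87}, it is the product of the central local constants of $\Sym^a\cT_f$. We show that each of these is $1$, using the formulas of \cite{Tat79}.

At any place, inertia acts on the Weil--Deligne representation of $\cT_f$ through a tame cyclic group of order dividing $12$. Since $Q\equiv1\bmod12$, the image of the Weil group is abelian. The semisimplification of the underlying Weil representation is thus $\psi\oplus\psi^{-1}$, where $\psi$ is a quasi-character with $\psi^{12}$ unramified. The monodromy operator does not affect the local constant of $\Sym^a\cT_f$: it is zero at the good places, and at the bad places the Weil representation has no inertia invariants. The local constant is therefore a product, over odd $j$ with $1\leq j\leq a$, of the factors
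\[ \epsilon(\tfrac12,\psi^j)\,\epsilon(\tfrac12,\psi^{-j})=\psi^j(-1). \]
Since $Q\equiv1\bmod24$, the element $-1$ is a twelfth power in $\FF_Q$, and so $\psi(-1)=1$.

As $a$ is odd and less than $\ell$, the sheaf $W_{a,\ell}$ has a perfect alternating pairing with values in $\ZZ_\ell(1)$. By (\ref{clean}) and Poincar\'e duality, $F$ is an isometry of a nondegenerate symmetric bilinear form on $H^1(\Ub_f,W_{a,\ell}/\ell)$. In odd characteristic every isometry $g$ satisfies $\det(-g)=(-1)^{\dim\ker(g-1)}$. Since $\det(-F)=1$, the lemma follows.
\end{proof}

Now fix distinct primes $\ell_1,\dots,\ell_k$ such that the geometric monodromy group of $T_{\ell_i}/\ell_i$ is $\SL_2(\FF_{\ell_i})$. Fix odd integers $a_i$ with $1\leq a_i\leq\ell_i-2$.

\begin{prop}\label{moment}
For all large even $d$,
\[ \limsup_{Q\to\infty}\ \frac1{\#\cP_d(\FF_Q)}\sum_{f\in\cP_d(\FF_Q)}\ \prod_{i=1}^k\bigl(\#S_{a_i,\ell_i}(f)-1\bigr)\leq\ell_1\cdots\ell_k . \]
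\end{prop}
\begin{proof}
Let $\Sigma_i$ be the sheaf $\Sym^{a_i}(T_{\ell_i}/\ell_i)(\frac{a_i+1}{2})$ on $U$. Let $\cU\subset U\times\cP_d$ be the complement of the divisor $f(t)=0$, with projection $\varphi:\cU\to\cP_d$. The characters $\chi_f$ come from one quadratic character $\chi$ on $\cU$. It is trivial along the section $t=\infty$, because $f$ is monic of even degree. Put
\[ \cH_i:=R^1\varphi_!(\Sigma_i\otimes\chi). \]
The boundary of $\cU$ is finite \'etale over $\cP_d$, and the ramification is tame on every fibre. So $\cH_i$ is locally constant \cite{Lau81}.

Let $X\to\cP_d$ be the finite \'etale cover that parametrizes tuples $(x_1,\dots,x_k)$ with $x_i$ a nonzero element of $\cH_i$. By (\ref{clean}), the sum in the statement is $\#X(\FF_Q)$. By the Lang--Weil estimate, it suffices to show that $X$ has at most $\ell_1\cdots\ell_k$ geometric connected components.

We first pass to characteristic zero. Let $R$ be the ring of Witt vectors of $\overline{\FF}_q$, and choose an embedding $R\subset\CC$. Lift the $b$ geometric points of $B$ to sections of $\mathbb A^1_R$; this lifts $U$, $\cP_d$ and $\cU$. By \cite[Exp.~XIII]{SGA1}, the tame sheaves $\Sigma_i$ on $\Ub$ extend to locally constant sheaves on $U_R$. On $U_\CC$ they have the same global monodromy groups and the same inertia groups as on $\Ub$. The construction above then gives a finite \'etale cover $X_R\to\cP_{d,R}$.

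The ordered version of $\cP_{d,R}$ is a fibre of the forgetful map $M_{0,b+1+d}\to M_{0,b+1}$. The corresponding fibre of $\overline M_{0,b+1+d}$ is a smooth proper compactification of it over $R$, whose boundary has relative normal crossings. For a finite \'etale cover of such a scheme, the geometric special and generic fibres have the same cohomology with coefficients in a prime field of characteristic different from $p$, equivariantly for any finite group of symmetries \cite[Prop 7.7]{EVW16}. Take $H^0$ and then invariants under the symmetric group. We find that $\overline X$ and $X_\CC$ have the same number of connected components.

Over $\CC$, the group $\pi_1(U_f(\CC),\infty)$ is generated by loops around the $b$ bad points and the $d$ zeros of $f$, with the single relation that their product is $1$. Let $g_1,\dots,g_b$ be the monodromies of the first $b$ loops on the stalk $\Sigma=\bigoplus_i\Sigma_i$ at $\infty$. They satisfy the hypotheses of \S\ref{Braid}, by $(*)$ and the choice of the $\ell_i$. The other $d$ loops act on $\Sigma\otimes\chi_f$ by $-1$.

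A $1$-cocycle with values in $\Sigma\otimes\chi_f$ is the same as a lift of this representation to the affine group of $\Sigma$, that is, an affine cocycle. Its class is nonzero in every summand exactly when it is nondegenerate. So the nondegenerate affine cocycles surject onto the fibre of $X_\CC$ over $f$.

The group $\pi_1(\cP_d(\CC))$ consists of the braids on $b+d$ strands that fix the first $b$ endpoints and become trivial when the last $d$ strands are deleted. Since the coefficients are constant along the section $\infty$, this group acts on cocycles by the usual Hurwitz action. A sequence of moves between two affine cocycles never crosses two fixed entries, so it is such a braid. Equivalent cocycles therefore lie on the same component of $X_\CC$, and Proposition \ref{orbits} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Choose $k$ with $2^{-k}<\varepsilon$. By Igusa's theorem we can choose primes $\ell_1,\dots,\ell_k$ as above. There are $\prod_i(\ell_i-1)/2$ choices of $(a_1,\dots,a_k)$. Let $d$ be even and so large that Proposition \ref{moment} holds for all of them.

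Suppose that $r_n(E_f)>0$ for some odd $n$. By Lemma \ref{weights}, there is a choice of $(a_1,\dots,a_k)$ for which every $S_{a_i,\ell_i}(f)$ is nonzero. By Lemma \ref{even} we then have
\[ \prod_{i=1}^k\bigl(\#S_{a_i,\ell_i}(f)-1\bigr)\geq\prod_{i=1}^k(\ell_i^2-1). \]
Sum Proposition \ref{moment} over all choices of $(a_1,\dots,a_k)$. The upper limit of the proportion of such $f$ is at most
\[ \prod_{i=1}^k\frac{\ell_i-1}{2}\cdot\frac{\ell_i}{\ell_i^2-1}=\prod_{i=1}^k\frac{\ell_i}{2(\ell_i+1)}<2^{-k}<\varepsilon .\qedhere \]
\end{proof}

\end{document}
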